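# $K$-theoretic Lagrangian classes for global targets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the $K$-theoretic Joyce-Safronov conjecture for targets that need not be critical loci. On an oriented quasi-projective $(-1)$-shifted symplectic derived scheme $M$, the homotopy $K$-theory of the local matrix factorisation categories glues after inverting $2$. An oriented Lagrangian defines a pullback from this $K$-theory, and also an element of it when the Lagrangian is proper over $M$. Both come from a class attached to any Lagrangian correspondence, for which we prove the composition law. When $M$ is a critical locus we recover the Lagrangian class of Choa-Oh. We also obtain a version for quotient stacks.

**Contents.** 1. Introduction. 2. Motives of matrix factorisations. 3. Charts. 4. Lagrangian classes on charts. 5. Globalisation. 6. Comparison with the specialisation. Appendix A. Orientations and square roots.

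## 1. Introduction

### Joyce-Safronov conjecture

Let $M$ be the derived critical locus of a function $f$ on a smooth variety $U$. Joyce and Safronov [JS, Conjecture 1.2] predicted that a proper Lagrangian $L\to M$, with an orientation and a spin structure, defines an object of $\mathrm{MF}(U,f)$. This category would then be a Fukaya category of $M$. Choa-Oh [CO] and Cao-Toda-Zhao [CTZ] constructed a $K$-theoretic shadow of the conjecture, namely a pullback
$$K(\mathrm{MF}(U,f))\longrightarrow K_0(L,\mathbb Z[\tfrac12]) \tag{1.1}$$
to the Grothendieck group of coherent sheaves on $L$.

Three problems remained.

- Both constructions need $M$ to be a critical locus. Moduli spaces of sheaves on a compact Calabi-Yau threefold are in general only known to be critical loci locally. The global case is posed as a question in [CTZ].
- The conjecture asks for an element on the left of (1.1). In [CTZ] it is found by duality, assuming that a certain pairing is perfect.
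- A Fukaya category needs a composition law for Lagrangian correspondences, and none was available outside critical loci.

We solve all three for quasi-projective schemes. Write $D(S)$ for the homotopy category of $\mathrm{KGL}[\frac12]$-modules over $S$, where $\mathrm{KGL}$ is the motivic spectrum of homotopy $K$-theory $KH$.

**Theorem** (Theorems 5.2 and 5.3). *An oriented quasi-projective $(-1)$-symplectic derived scheme $M$ carries a canonical object $\Phi_M\in D(M)$. On a critical chart $(U,f)$ it represents $KH(\mathrm{MF}(-,f))[\frac12]$, twisted by the orientation.*

*An oriented quasi-projective Lagrangian correspondence $M_1\xleftarrow{a}L\xrightarrow{b}M_2$ defines a canonical morphism*
$$[L]:a^*\Phi_{M_1}\longrightarrow b^!\Phi_{M_2}.$$
*The diagonal gives the identity, and $[L_1\times_{M_2}L_2]=[L_2]\circ[L_1]$. The classes are compatible with products.*

An orientation of $M$ includes a parity, which is the dimension of its critical charts modulo $2$. A square root of $K_M$ gives an orientation of either parity (Appendix A). For sheaves on Calabi-Yau threefolds such square roots exist by [JU]. No spin structure is needed.

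Put $K^{\rm crit}_n(M):=\operatorname{Hom}(1[n],\Phi_M)$. These groups satisfy Mayer-Vietoris, and they equal $KH_n(\mathrm{MF}(U,f))[\frac12]$ when $M=\mathrm{Crit}(f)$. Taking $M_2$ or $M_1$ to be a point, a Lagrangian $L\to M$ gives
$$L^!:K_0^{\rm crit}(M)\to K_0(L,\mathbb Z[\tfrac12]),\qquad\text{and}\qquad \mu_L\in K_0^{\rm crit}(M)\ \text{ if $L\to M$ is proper.}$$
Without the hypothesis on the pairing, $\mu_L$ is new even for critical loci.

### Comparison

**Theorem** (Theorem 6.1 and Corollary 6.2). *If $M=\mathrm{Crit}(f)$, then $L^!$ restricts on $K(\mathrm{MF}(U,f))$ to the Choa-Oh class multiplied by $\sqrt{K_U}$. For any $M$ and projective oriented Lagrangians $L_1,L_2$,*
$$\chi\big(L_1\times_ML_2,\widehat{\mathcal O}^{\rm vir}\big)=\chi\big(L_2,\,L_2^!\,\mu_{L_1}\big),$$
*where $\widehat{\mathcal O}^{\rm vir}$ is the Oh-Thomas virtual structure sheaf.*

### Stacks

For an Artin stack we define $K^{\rm crit}$ as a limit over smooth charts. This is a theory of Borel type.

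**Theorem** (Theorem 5.4). *Oriented Lagrangian correspondences between quotient stacks, with $b$ projective, act on $K^{\rm crit}$ compatibly with composition and products.*

This is the kind of functoriality that a Hall product requires. We do not discuss orientations for Hall algebras.

### Globalisation

Locally, $[L]$ is multiplication by a Clifford factorisation. The difficulty is that there is no perverse $t$-structure in $K$-theory, so local objects and classes cannot be glued from double and triple overlaps of an open cover.

We use *split* covers instead. These are smooth maps $p$ for which $p_\sharp1\to1$ has a section, and descent along them holds already in the homotopy category. We show that $M$ has a split cover that is a single critical locus (Proposition 5.1), and that $L$ has a split cover with a single Clifford factorisation (Proposition 4.2).

The factorisations we need are singled out by a rank condition at each point, which comes from Lemma 3.3. Direct sums satisfy the condition, and this gives the composition law. The class of the diagonal then supplies the gluing isomorphisms for $\Phi_M$.

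All results concern $KH$ with $2$ inverted. We do not construct objects of $\mathrm{MF}(U,f)$ itself.

### Other works

The Donaldson-Thomas perverse sheaf was glued in [BBDJS]. As reported in [CO], Khan-Kinjo-Park-Safronov [KKPS] have announced Lagrangian classes for that sheaf.

Hennion-Holstein-Robalo [HHR] glue the categories $\mathrm{MF}(U,f)$ up to isotopy, given an additional spin datum, and suggest applying localising invariants. The existence of $\Phi_M$ in the presence of that datum is to be expected from their work. Our construction is independent of theirs, but Proposition 5.1 is guided by their principle that critical charts differ by quadratic bundles up to $\mathbb A^1$-homotopy.

Clifford factorisations as virtual classes go back to [PV]; see also [OT, Ku, CO]. Our potentials are a form of Park's locked forms [Pa]. The use of a pointwise condition with a contractible space of choices follows Borisov-Joyce [BJ]. The motive of a matrix factorisation category is due to Blanc-Robalo-Toën-Vezzosi [BRTV], and descent in homotopy categories is in the spirit of Balmer [Ba].

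### Conventions

We work over $\mathbb C$. Derived schemes and Artin stacks are of finite presentation and have affine diagonal. A derived scheme is *quasi-projective* if it has a locally closed embedding in a projective space. The category $D(S)$ only depends on the classical truncation of $S$. Dimensions are taken to be constant, by working on connected components.

## 2. Motives of matrix factorisations

### 2.1. Split covers

We use the six operations on $D(S)$ [CD]. The unit $1$ is compact, and the pullbacks to the points of $S$ are jointly conservative [BH, Proposition B.3]. For smooth $p$, the functor $p^*$ has a left adjoint $p_\sharp$ satisfying base change and the projection formula. For a closed embedding $i:Z\subset V$ we write $H_Z(V,A):=\operatorname{Hom}(1,i^!A)$.

A line bundle on a quasi-projective scheme has a unique unipotent square root in $K^0[\frac12]$ [OT, Lemma 5.1]. We give a vector bundle $\Lambda$ the Thom class $\operatorname{th}(\Lambda)$ equal to its Koszul class times $\sqrt{\det\Lambda}$. These classes are multiplicative, and we use them to identify $p^!$ with $p^*$ for smooth $p$.

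Call a smooth map $p:Y\to S$ *split* if $p_\sharp1\to1$ has a section. Split maps are stable under base change and composition. Affine bundles are split. By duality, so is a smooth projective map for which $[Rp_*\mathcal O]$ is a unit in $K^0(S)[\frac12]$.

**Lemma 2.1.** *Let $p:Y\to S$ be split. Then $D(S)$ is equivalent to the category of objects of $D(Y)$ equipped with an isomorphism of their two pullbacks to $Y\times_SY$ that satisfies the cocycle condition in $D(Y\times_SY\times_SY)$. In particular $p^*$ is faithful, and a morphism descends if its two pullbacks agree.*

*Proof.* By the projection formula, the counit $p_\sharp p^*\to\mathrm{id}$ has a natural section. Since $D(S)$ is idempotent complete, $p^*$ is monadic [Ch, §3]. By base change, algebras over the monad $p^*p_\sharp$ are the same as descent data [BR]. ∎

An étale double cover is split. Descending $1$ with a sign, we may therefore twist objects by a $\mu_2$-torsor.

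We will use two standard facts without further comment.

- A quasi-projective derived scheme has an affine bundle over it with affine total space [Jou].
- If $X\subset U$ is a closed embedding of affine derived schemes with $U$ smooth, any smooth affine $X'\to X$ has the form $X\times_UU'$ with $U'\to U$ smooth and affine [St, Tag 07M8].

### 2.2. Matrix factorisations

Let $w$ be a function on a smooth quasi-projective $V$. On smooth $V$-schemes, the presheaf $V'\mapsto KH(\mathrm{MF}(V',w))[\frac12]$ is an $\mathbb A^1$-invariant Nisnevich sheaf of $K$-modules satisfying the projective bundle formula. It is therefore represented by an object $\mathcal K_w\in D(V)$, the motivic realisation of [BRTV, §3.2].

The object $\mathcal K_w$ commutes with smooth pullback and is supported on $\mathrm{Crit}(w)\cap w^{-1}(0)$. A factorisation supported on $Z$ has a class in $H_Z(V,\mathcal K_w)$. Tensor products of factorisations give associative and commutative pairings
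$$\mathcal K_v\otimes\mathcal K_w\to\mathcal K_{v+w}.$$

By [BRTV] we have $\mathcal K_0=1\oplus1[1]$, and hence $H_Z(V,\mathcal K_0)=K_0(Z,\mathbb Z[\frac12])$. The class of a $2$-periodic complex is its signed cohomology $h=h^+-h^-$. Indeed, the filtration by boundaries and cycles deforms the complex over $\mathbb A^1$ to the sum of its cohomology and a contractible complex.

### 2.3. Clifford classes

For an orthogonal bundle $(E,q_E)$ of even rank, let $\mathfrak o(E)$ be the $\mu_2$-torsor of the two families of maximal isotropic subspaces. It is taken to be trivial in rank zero. It is multiplicative in direct sums, and it is unchanged by isotropic reduction. We orient the hyperbolic bundle $H(\Lambda)=\Lambda\oplus\Lambda^*$ by $\Lambda$.

Let $s$ be a section of $E$. A maximal isotropic subbundle $\Lambda$ gives a Clifford module $S_\Lambda$, and a factorisation $(S_\Lambda,s)$ of $q_E(s)$ supported on $Z(s)$. The factorisations for $\Lambda$ and $\Lambda'$ differ by a line bundle whose square is the ratio of the determinants, and by a shift when the families differ [CO, §3 and Appendix A]. So the class $[S_\Lambda,s]\sqrt{\det\Lambda}$ depends on $\Lambda$ only through this sign.

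The bundle of all maximal isotropic subspaces is a split cover. Hence the class descends to
$$c(E,s)\in H_{Z(s)}\big(V,\mathcal K_{q_E(s)}\otimes\mathfrak o(E)\big).$$
It commutes with pullback and is multiplicative in direct sums. For a section $y$ of $\Lambda$ we have $c(H(\Lambda),(y,0))=y^*\operatorname{th}(\Lambda)$.

## 3. Charts

### 3.1. Potentials

Let $X\subset U$ be a closed embedding of an affine derived scheme in a smooth affine variety. Choose a model
$$\mathcal A=\mathcal O(U)[\xi_k,\zeta_j,\dots],\qquad \delta\xi_k=s_k,\qquad \delta\zeta_j=\textstyle\sum_k t_{jk}\xi_k,$$
with $\xi_k$ in degree $-1$ and $\zeta_j$ in degree $-2$. The module
$$\mathcal I_X:=\mathcal A^{-1}/\delta\mathcal A^{-2}=\pi_0\operatorname{fib}(\mathcal O_U\to\mathcal O_X)$$
has a map $\sigma:\mathcal I_X\to\mathcal O_U$ onto the ideal of $X_{\rm cl}$. We also write $\sigma$ for the induced map on $\operatorname{Sym}^2\mathcal I_X$.

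At a point $x\in X$, the dual of the fibre of $\mathcal I_X$ is $N_x:=H^1(T_{X/U}|_x)=\ker t(x)$. With $D=ds$ we have an exact sequence
$$0\to T_xX\to T_xU\xrightarrow{D}N_x\to H^1(T_X|_x)\to0. \tag{3.1}$$

Let $\mathcal E(X)=[\mathcal A\to\Omega^1_{\mathcal A}]$ be the de Rham complex modulo $F^2$, with total differential $\delta+d$. Let $\mathcal E(X/U)$ be its relative version.

The completed de Rham complex of $X$ has no negative cohomology, its $H^0$ consists of locally constant functions, and $H^1(F^2)$ maps to zero in its $H^1$ [BBJ, §5]. Consequently, the space of closed $2$-forms of degree $-1$ is naturally equivalent to the space of $0$-cocycles of $\mathcal E(X)$ whose function part vanishes on $X_{\rm red}$. Paths of closed forms lift too, since this is an equivalence of spaces.

Now let $M$ be a $(-1)$-symplectic stack and let $X\to M$ be smooth of relative dimension $e(X)$. Write $\theta\in\mathcal E(X)$ for the cocycle corresponding to the symplectic form. A *potential* is a function $f$ on $U$ together with a homotopy from $f$ to $\theta$ in $\mathcal E(X/U)$.

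Potentials exist because $d:\mathcal A^{-1}\to(\Omega^1_{\mathcal A/U})^{-1}$ is bijective. They pull back along maps of embeddings. To a potential we may add any $Q\in\operatorname{Sym}^2\mathcal I_X$, because
$$(\delta+d)\textstyle\sum Q_{kl}(s_k\xi_l-\xi_k\,d\xi_l)=\sum Q_{kl}s_ks_l\quad\text{in }\mathcal E(X/U).$$

Lifting the homotopy to $\mathcal E(X)$, we may assume that $\theta=f-\lambda$ with $\lambda\in\mathcal A^{-1}\otimes\Omega^1_U$. The cocycle condition says that $\lambda$ lifts $df$ to $\mathcal I_X\otimes\Omega^1_U$. So $\lambda$ gives linear maps
$$\alpha:N_x\to T_x^*U,\qquad \alpha D=\operatorname{Hess}_xf.$$
The $2$-form is $\pm d\lambda$. Hence the pairing that $\alpha$ induces between $H^1(T_X|_x)$ and $T_xX$ is, up to sign, the pullback of the perfect pairing between $H^1(T_M|_x)$ and $H^0(T_M|_x)$.

In particular $\alpha(n)=0$ implies $n\in\operatorname{im}D$. Thus $\alpha$ is injective exactly when the Hessian is nondegenerate on
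$$G_x:=T_xU/T_xX.$$
This is an open condition on $x$. Where it holds, the components of $df$ generate the ideal of $X_{\rm cl}$.

**Definition 3.1.** A *chart* of $M$ is a triple $(X,U,f)$ as above with $\alpha$ injective at every point. We shrink $U$ so that $X_{\rm cl}=\mathrm{Crit}(f)$. The *weight* of the chart is $\operatorname{wt}X:=\dim U-e(X)$.

Charts pull back along smooth affine maps $X'\to X$. Every affine critical chart of the underlying d-critical locus [Jo, BBJ] comes from a chart, since its function differs from a potential by an element of $\sigma(\operatorname{Sym}^2\mathcal I_X)$.

### 3.2. The symbol of a Lagrangian

Let $M_1\xleftarrow aL\xrightarrow bM_2$ be a Lagrangian correspondence, that is, a Lagrangian in $\overline{M}_1\times M_2$.

**Definition 3.2.** A *chart* of $L$ over charts $X_1,X_2$ is an affine derived scheme $Z$ with a map to $X_1\times_{M_1}L\times_{M_2}X_2$, such that $Z\to L\times_{M_2}X_2$ is smooth.

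Let $e(Z)$ be the relative dimension of $Z\to L$. Choose a closed embedding $Z\subset V$ over $U_1\times U_2$, with $V$ affine and $p=(p_1,p_2):V\to U_1\times U_2$ smooth. Put $w:=p_2^*f_2-p_1^*f_1$.

The two potentials and the Lagrangian structure combine to give a nullhomotopy $\eta$ of $w$ in $\mathcal E(Z/V)$. Since $d$ kills $\mathcal O(V)$, the element $-d\eta$ is a cocycle of degree $-2$ in $\Omega^2_{Z/V}$. It defines a quadratic form $q_x$ on $N_x=H^1(T_{Z/V}|_x)$, which we call the *symbol*.

The symbol does not depend on models or representatives. It is natural in the embedding $Z\subset V$, and it is additive under concatenation of homotopies.

**Lemma 3.3.** *Let $c$ be the natural map from $N_x$ to the corresponding space for $X_1\times X_2\subset U_1\times U_2$, and put $\alpha=(-\alpha_1,\alpha_2)$.*

1. *There is $\tilde q\in\operatorname{Sym}^2\mathcal I_Z$ with $\sigma(\tilde q)=w$ that restricts to $q_x$ for every $x\in Z$.*
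2. *We have $2q_x(n,Dv)=\langle\alpha(cn),dp(v)\rangle$ for $n\in N_x$ and $v\in T_xV$.*
3. *The number $\dim N_x+\dim\operatorname{rad}q_x$ is independent of $x$, and equals*
$$r:=2(\dim V-e(Z))-\operatorname{wt}X_1-\operatorname{wt}X_2-\operatorname{vdim}L.$$

*Proof.* Take a model of $Z$ over $\mathcal O(V)$ that receives strict maps from the models of $X_1$ and $X_2$. In $\mathcal E(Z)$ the homotopy satisfies $(\delta+d)\eta=w-\sum\xi_k\lambda_k$, where $\sum\xi_k\lambda_k$ is the pullback of the difference of the two forms $\lambda$. After adding a coboundary,
$$\eta=\textstyle\sum\psi_k\xi_k-\sum q_{kl}\,\xi_k\,d\xi_l+\sum\zeta_j\beta_j+\sum\xi_k\xi_l\gamma_{kl},$$
with $(q_{kl})$ symmetric and $\beta_j,\gamma_{kl}\in\Omega^1_V$. The symbol is the restriction of $(q_{kl})$ to $N_x$.

The coefficient of $d\xi_l$ in our equation gives $\psi_l=\sum q_{kl}s_k$. The function part then gives $w=\sum q_{kl}s_ks_l$, which is (1). At a point of $Z$, the coefficient of $\xi_k$ gives
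$$\textstyle 2\sum_l q_{kl}\,ds_l-\sum_j t_{jk}\beta_j=\lambda_k .$$
Evaluating on $N_x=\ker t(x)$ proves (2).

For (3), write $M=\overline M_1\times M_2$, $X=X_1\times X_2$, $U=U_1\times U_2$ and $W=\operatorname{im}D\subset N_x$. All complexes are restricted to $x$. Since $\alpha$ is injective and $dp$ is surjective, (2) gives $W^\perp=\ker c$. Comparing the sequences (3.1) for $Z$ and $X$, we find
$$W^\perp/(W\cap W^\perp)=H:=\ker\big(H^1(T_L)\to H^1(T_M)\big),\qquad W/(W\cap W^\perp)=T_xU/T_xX. \tag{3.2}$$

The Lagrangian condition identifies $H^1(T_{L/M})$ with $H^1(T_L)^*$, and the resulting map $H^1(T_L)^*\to H^1(T_L)$ is symmetric. It therefore induces a nondegenerate form on its image $H$.

The $2$-form underlying the Lagrangian structure is $d\eta$. An element $n\in\ker c$ defines the cocycle $(n,0)$ of $T_{Z/X}$, and its pairing with $n'\in N_x$ is $d\eta(n,n')$. So $q_x$ induces on $H$ a nonzero multiple of the form just described. Hence $\operatorname{rad}q_x\subset W$, and therefore
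$$\dim N_x+\dim\operatorname{rad}q_x=\dim W+\dim W^\perp=2\dim W-\dim U+\dim T_xX+\dim H .$$

Let $h^i$ and $m^i$ be the dimensions of $H^i(T_L)$ and $H^i(T_M)$. Then
$$\dim W=\dim V-h^0+h^{-1}-e(Z),\qquad \dim T_xX=m^0-m^{-1}+e(X).$$
Since $H^i(T_{L/M})=H^{2-i}(T_L)^*$, the long exact sequence of $T_{L/M}\to T_L\to T_M$ gives
$$m^0-m^{-1}+\dim H=h^3-h^2+h^1+h^0-h^{-1}.$$
Substituting these three formulae proves (3). ∎

From now on we fix a parity $\varepsilon_i$ for each $M_i$, and only use charts whose weight has that parity. We assume $\operatorname{vdim}L\equiv\varepsilon_1+\varepsilon_2 \pmod 2$, so that $r$ is even.

## 4. Lagrangian classes on charts

### 4.1. Envelopes

**Definition 4.1.** Let $V'\to V$ be smooth and quasi-projective, and put $Z'=Z\times_VV'$. An *envelope* on $V'$ is an orthogonal bundle $(E,q_E)$ of rank $r$ with a surjection $\varphi:E^*\to\mathcal I_Z|_{V'}$ such that

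- the section $s=\sigma\varphi$ satisfies $q_E(s)=w$, and
- the dual injection $N_x\to E_x$ is isometric for every $x\in Z'$.

The zero locus of $s$ is $Z'_{\rm cl}$. Surjectivity only has to be checked along $Z'$, since we may shrink $V'$. By Lemma 3.3(3), the rank condition says that $N_x$ is coisotropic in $E_x$. Hence
$$\mathfrak o(E)_x=\mathfrak o(N_x/\operatorname{rad}q_x). \tag{4.1}$$

**Proposition 4.2.** *There is an envelope for which $Z'\to Z$ is split. There are a $\mu_2$-torsor $\mathfrak o(Z)$ on $Z$ and a unique class*
$$\kappa_Z\in H_Z(V,\mathcal K_w\otimes\mathfrak o(Z))$$
*that pull back to $\mathfrak o(E)$ and $c(E,s)$ for every envelope.*

*Proof.* We construct a universal envelope. Choose generators $\mathcal O^n\to\mathcal I_Z$ and a lift $q_0\in\operatorname{Sym}^2\mathcal O^n$ of $\tilde q$. Consider the submodule of those $Q\in\operatorname{Sym}^2\mathcal O^n$ that satisfy $\sigma(Q)=0$ and vanish on every $N_x$. Its formation commutes with smooth base change, and it contains the kernel of $\operatorname{Sym}^2\mathcal O^n\to\operatorname{Sym}^2\mathcal I_Z$. Write it as the image of a map $\beta:\mathcal O^k\to\operatorname{Sym}^2\mathcal O^n$.

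Let $V_m$ be the scheme of tuples $(v,E,\varphi,u)$, where $v\in V$, the subspace $E\subset\mathbb C^m$ is nondegenerate of dimension $r$ for the standard form, $\varphi:E^*\to\mathbb C^n$ surjects onto the fibre of $\mathcal I_Z$ at $v$, and $u\in\mathbb C^k$ satisfies
$$\varphi(q_E)=q_0(v)+\beta_v(u).$$
The derivative of this equation in $\varphi$ has image $\varphi(E^*)\cdot\mathbb C^n$. The image of $\beta_v$ contains $R\cdot\mathbb C^n$, where $R$ is the kernel of the map from $\mathbb C^n$ to the fibre of $\mathcal I_Z$. These two subspaces span $\operatorname{Sym}^2\mathbb C^n$, so $V_m\to V$ is smooth.

The scheme $V_m$ has a tautological envelope. Any envelope on an affine $V'$ is pulled back from some $V_m$, because an orthogonal bundle on an affine scheme is an orthogonal summand of a standard trivial one.

Let $\pi_m:Z_m\to Z$ be the restriction of $V_m\to V$. We claim that
$$\operatorname{colim}_m\pi_{m\sharp}1\xrightarrow{\ \sim\ }1. \tag{4.2}$$
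It suffices to check this at a point $x$, with residue field $F$. The fibre of $\pi_m$ is an affine bundle over the variety of pairs consisting of $E\subset F^m$ and an isometric injection $N_x\to E$.

Fix one nondegenerate space $E_0\supset N_x$ of dimension $r$. By Witt's theorem, the variety of pairs is the quotient of the variety $\mathrm{Emb}(E_0,F^m)$ of isometric embeddings by the group of isometries of $E_0$ that fix $N_x$ pointwise. As $N_x$ is coisotropic, this group is the vector group $\Lambda^2\operatorname{rad}q_x$. So the fibre has the motive of $\mathrm{Emb}(E_0,F^m)$.

Identify $F^{m+2r}$ with $F^m\oplus H(E_0)$, and let $u\mapsto u^\flat$ be the linear map $E_0\to E_0^*$ with $\langle u,u^\flat\rangle=q_{E_0}(u)$. For an embedding $g$, the two families
$$u\mapsto(g(u),tu,0),\qquad u\mapsto\big(t\,g(u),\,u,\,(1-t^2)u^\flat\big)$$
consist of isometric embeddings and agree at $t=1$. They give an $\mathbb A^1$-homotopy from the inclusion $\mathrm{Emb}(E_0,F^m)\to\mathrm{Emb}(E_0,F^{m+2r})$ to a constant map. This proves (4.2).

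For large $m$ the fibres of $\pi_m$ are connected, and by (4.1) the torsor $\mathfrak o(E)$ is constant along them. It therefore descends to a torsor $\mathfrak o(Z)$.

Since $1$ is compact, (4.2) shows that $\pi_m$ is split for large $m$, and that any two sections of $\pi_{m\sharp}1\to1$ agree after increasing $m$. The tautological Clifford classes are compatible morphisms $\pi_{m\sharp}1\to i^!\mathcal K_w\otimes\mathfrak o(Z)$. Composing with a section defines $\kappa_Z$.

Now take any envelope. Passing to an affine bundle, we may assume that $V'$ is affine. The envelope then comes from a map $V'\to V_m$, which gives a section of $\pi_{m\sharp}1\to1$ over $Z'$. By the uniqueness of sections over $Z'$, we get $\kappa_Z|_{V'}=c(E,s)$. Finally, $\kappa_Z$ is unique because $\pi_m$ is split. ∎

### 4.2. The class and its properties

Put $\Psi_X:=\mathcal K_f|_X$. Multiplication by $\kappa_Z$ gives
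$$p_1^*\mathcal K_{f_1}\otimes i_*\mathfrak o(Z)\longrightarrow p_2^*\mathcal K_{f_2}=p_2^!\mathcal K_{f_2}. \tag{4.3}$$
As $\mathcal K_{f_2}$ is supported on $X_2$, this is the same as a morphism
$$[Z]:a^*\Psi_{X_1}\longrightarrow b^!\Psi_{X_2}\otimes\mathfrak o(Z)\qquad\text{in }D(Z).$$
We compose such morphisms in the usual way for cohomological correspondences: pass to the adjoints $b_!a^*\Psi\to\Psi$ and use base change.

**Proposition 4.3.**

1. *The pair $(\mathfrak o(Z),[Z])$ is independent of $V$.*
2. *It commutes with smooth pullback along affine $Z'\to Z$.*
3. *Let $Z_1$ and $Z_2$ be charts of $L_1$ over $X_1,X_2$ and of $L_2$ over $X_2,X_3$. Then $Z=Z_1\times_{X_2}Z_2$ is a chart of $L_1\times_{M_2}L_2$, with $\mathfrak o(Z)=\mathfrak o(Z_1)\otimes\mathfrak o(Z_2)$ and $[Z]=[Z_2]\circ[Z_1]$.*
4. *Let $L$ be the diagonal of $M$, let the chart $X_2$ be pulled back from $X_1$ along a smooth map $j:U_2\to U_1$, and let $Z=X_2$. Then $\mathfrak o(Z)$ is trivial and $[Z]$ is the pullback isomorphism $j^*\Psi_{X_1}=\Psi_{X_2}$.*
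5. *For products of correspondences, $[Z\times Z']$ and $[Z]\boxtimes[Z']$ commute with the pairings $\Psi_X\boxtimes\Psi_{X'}\to\Psi_{X\times X'}$.*

*Proof.* By Proposition 4.2, an identity between the classes $\kappa$ can be checked using envelopes on a split cover.

(1) Two choices of $V$ are dominated by their fibre product over $U_1\times U_2$. So let $V'\to V$ be smooth with $Z\subset V'$, and put $\Lambda=T_{V'/V}$. Choose a section $y$ of $\Lambda$ that vanishes on $Z$ and whose vertical derivative along $Z$ is the identity, and lift it to the module $\mathcal I$ of $Z\subset V'$. This gives $N'_x=N_x\oplus\Lambda_x$, and the symbol is pulled back from $N_x$.

If $(E,s)$ is an envelope for $V$, then $(E\oplus H(\Lambda),(s,y,0))$ is an envelope for $V'$. So $\kappa_Z$ is multiplied by $y^*\operatorname{th}(\Lambda)$. Near $Z$ the zero locus of $y$ is étale over $V$, and this multiplication is exactly the purity isomorphism used in (4.3).

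(2) Write $Z'=Z\times_VV'$ with $V'\to V$ smooth. Envelopes pull back.

(3) Take $V=V_1\times_{U_2}V_2$, so that $w=w_1+w_2$. The complex $T_{Z/V}$ is the homotopy fibre product of $T_{Z_1/V_1}$ and $T_{Z_2/V_2}$ over $T_{X_2/U_2}$, and $H^0(T_{X_2/U_2}|_x)=0$. Hence $N_x\to N_{1,x}\oplus N_{2,x}$ is injective. It is isometric because the Lagrangian structure of the composite is the concatenation of the two homotopies.

We have $\operatorname{vdim}M_2=0$, $\dim V=\dim V_1+\dim V_2-\dim U_2$ and $e(Z)=e(Z_1)+e(Z_2)-e(X_2)$. Lemma 3.3(3) therefore gives $r=r_1+r_2$. So the direct sum of envelopes for $Z_1$ and $Z_2$ is an envelope for $Z$, and $\kappa_Z=\kappa_{Z_1}\cdot\kappa_{Z_2}$.

The adjoint of $[Z]$ is obtained from (4.3) by applying $p_{2!}$ and the trace $p_{2!}p_2^!\to\mathrm{id}$. Traces are compatible with base change, composition and the projection formula. The claim follows from the associativity of the pairings.

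(4) Take $V$ to be an affine neighbourhood in $U_1\times U_2$ of the graph $\Gamma$ of $j$, and put $\Lambda=p_2^*j^*T_{U_1}$. Choose a section $y$ of $\Lambda$ that cuts out $\Gamma$ and whose derivative in the direction of $U_1$ is the identity along $\Gamma$. Taylor expansion gives
$$w=\langle y,z\rangle,\qquad z=-p_2^*j^*df_1-B(y),$$
where $B$ is symmetric and equals $\frac12\operatorname{Hess}f_1$ at points of $Z$.

We have $N_x=N_{X_2,x}\oplus D(T_xU_1)$. The symbol vanishes on the first summand, because the two potentials agree on $\Gamma$. By Lemma 3.3(2),
$$q_x(n+Dv)=-\langle\alpha_1n,v\rangle-B(v,v).$$
Lift $y$ to $\mathcal I_Z$ using $Z\subset\Gamma$, and lift $df_1$ using $\lambda_1$. This lifts the section $(y,z)$ of $H(\Lambda)$, and the dual map is
$$n+Dv\longmapsto(v,\,-\alpha_1n-Bv). \tag{4.4}$$
It is injective and isometric, and $r=2\dim U_1$. So $H(\Lambda)$ is an envelope.

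Its Clifford factorisation is the Koszul factorisation of $(y,z)$, which is isomorphic to $\mathcal O_\Gamma$ in $\mathrm{MF}(V,w)$. Thus (4.3) sends a factorisation $F$ to $F\otimes\mathcal O_\Gamma\cdot\sqrt{\det\Lambda}$. This is restriction to $\Gamma=U_2$ followed by the purity isomorphism for $p_2$.

(5) The external direct sum of envelopes is an envelope. ∎

The identifications of torsors in this proof come from direct sums and isotropic reductions. They are therefore associative and compatible with each other.

### 4.3. Change of charts and orientations

Let $j:X'\to X$ be a smooth map over $M$ between two charts, with unrelated embeddings and potentials. Then $Z=X'$ is a chart of the diagonal. We write its class as
$$[j]:j^*\Psi_X\to\Psi_{X'}\otimes\mathfrak o(j).$$
By Proposition 4.3(3), these morphisms are compatible with composition of maps. They are also isomorphisms. If $j=\mathrm{id}$, the inverse is obtained by exchanging the two charts, by (3) and (4). In general we factor $j$ through the pullback chart and use (4) again.

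A chart $Z'$ of $L$ over $X_1',X_2'$ *refines* a chart $Z$ over $X_1,X_2$ if we are given compatible smooth maps $j_i:X_i'\to X_i$ and $Z'\to Z\times_{X_2}X_2'$. Any two charts have a common refinement, formed by fibre products over $L$, $M_1$ and $M_2$. For a refinement,
$$[Z']\circ[j_1]=([j_2]\circ[Z])|_{Z'}. \tag{4.5}$$
Indeed, by Proposition 4.3(2) and (3), both sides are the class of $Z'$ regarded as a chart over $X_1,X_2'$.

**Definition 4.4.** An *orientation* of $M$ consists of a parity, a $\mu_2$-torsor $\mathfrak o(X)$ on each chart, and isomorphisms $\mathfrak o(X')\cong j^*\mathfrak o(X)\otimes\mathfrak o(j)$ compatible with composition. An *orientation* of $L$ is a trivialisation of $a^*\mathfrak o(X_1)\otimes\mathfrak o(Z)\otimes b^*\mathfrak o(X_2)$ on each chart, compatible with refinement.

Since torsors glue, it is enough to give these data on a class of charts that covers and is closed under common refinement. In particular, Proposition 4.3 orients diagonals, composites and products. A derived critical locus $\mathrm{Crit}(f)$, with $f$ vanishing on its reduction, is oriented by its own model through Proposition 4.3(4).

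Definition 4.4 extends the usual notions. Square roots of $K_M$ give orientations of $M$ (Proposition A.1). For a critical target, orientations of $L$ are those of [CO] (Section 6).

For an oriented $M$ we put $\Phi_X:=\Psi_X\otimes\mathfrak o(X)$. The classes become $[j]:j^*\Phi_X\xrightarrow{\sim}\Phi_{X'}$ and $[Z]:a^*\Phi_{X_1}\to b^!\Phi_{X_2}$.

## 5. Globalisation

### 5.1. A single critical chart

The quadratic forms needed to make a potential nondegenerate may not exist globally. We pass to the space of all such forms, and show that it is a split cover.

**Proposition 5.1.** *Let $S$ be a quasi-projective derived scheme that is smooth over $M$. For either parity there is a chart $X$ with a split map $X\to S$ over $M$.*

*Proof.* We may assume that $S$ is affine. Choose an embedding $S\subset U_0$, a potential $f_0$, and generators $g=(g_1,\dots,g_n)$ of $\mathcal I_S$. Let $\mathcal G$ be the tautological bundle on $\mathrm{Gr}(m,l)$, and let $B$ be the total space of the bundle of quadratic forms on $\mathcal O^n\oplus\mathcal G$.

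Embed $S\times B$ in $U_0\times\operatorname{tot}(\mathcal G|_B)$ by the zero section. With $Q$ the tautological form and $z$ the fibre coordinate of $\mathcal G$, put
$$f=f_0+Q(g,z).$$
Let $Y_{m,l}\subset S\times B$ be the open set where $f$ is nondegenerate. After removing the degenerate locus from the ambient space and passing to an affine bundle, we get a chart over $Y_{m,l}$. Its weight is $\dim U_0-e(S)+m$, and we take $m$ of the appropriate parity. It remains to show that $\pi:Y_{m,l}\to S$ is split for some $m$ and $l$.

The $Y_{m,l}$ form a directed system, by increasing $l$ and by adding a hyperbolic plane to $(\mathcal G,Q)$. Pass to a cofinal sequence. The monomials $c^I$ in the even Chern classes $c_2(\mathcal G),c_4(\mathcal G),\dots$ are compatible with the transition maps, and only finitely many are nonzero at each stage. They define a morphism of $\mathrm{MGL}[\frac12]$-modules over $S$,
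$$\operatorname{colim}\pi_\sharp1\longrightarrow\bigoplus_I1(|I|)[2|I|]. \tag{5.1}$$
We claim that it is an isomorphism.

It suffices to check this at a point $x$. Both sides are then connective. Since $\mathrm{MGL}\to H\mathbb Z$ has $1$-connective fibre [Ho], we may check it in Voevodsky motives with $\mathbb Z[\frac12]$-coefficients.

Put $G_x=T_xU_0/T_xS$ and $k=\dim G_x$. The derivative of $g$ is injective on $G_x$. So the Hessian makes the fibre of $Y_{m,l}$ an affine bundle over the variety of pairs consisting of $\mathcal G$ and a nondegenerate form on $G_x\oplus\mathcal G$.

As $l\to\infty$, these varieties approximate the stack of orthogonal spaces of dimension $k+m$ with a linear injection of $G_x$ and a complement. This stack is an affine bundle over an open substack of a vector bundle on $BO_{k+m}$, whose complement has codimension $m+1$. Hence the left side of (5.1) becomes the motive of $\operatorname{colim}_nBO_n$, and the $c_i(\mathcal G)$ become the universal Chern classes.

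The variety of maximal isotropic subspaces of the universal bundle on $BO_{2n+1}$ has a relative zero-cycle whose degree is a power of $2$ [EG]. So with $2$ inverted, the motive of $BO_{2n+1}$ is a summand of the motive of $B(GL_n\times\mu_2)$, which is that of $BGL_n$. It is therefore a sum of Tate motives $1(d)[2d]$, finitely many for each $d$, and is determined by its Chow groups. These form the ring $\mathbb Z[\frac12][c_2,\dots,c_{2n}]$ [To]. This proves the claim.

The summand $I=0$ of (5.1) gives a section of $\operatorname{colim}\pi_\sharp1\to1$. By compactness it lifts to a finite stage. Extending scalars to $\mathrm{KGL}[\frac12]$ completes the proof. ∎

### 5.2. The main theorems

**Theorem 5.2.** *Let $M$ be an oriented quasi-projective $(-1)$-symplectic derived scheme. There is an object $\Phi_M\in D(M)$ with isomorphisms $\Phi_M|_X\cong\Phi_X$ for all charts $X$, compatible with the maps $[j]$. It is unique up to unique isomorphism.*

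*Proof.* Take a split chart $X\to M$. The fibre powers of $X$ over $M$ are affine, and they become charts by pullback from one factor. The isomorphism $[\mathrm{pr}_2]^{-1}[\mathrm{pr}_1]$ on $X\times_MX$ satisfies the cocycle condition, because the maps $[j]$ are compatible with composition. So $\Phi_X$ descends by Lemma 2.1.

For any other chart $X'$, the maps $[j]$ identify the pullbacks of $\Phi_M$ and $\Phi_{X'}$ to $X'\times_MX$. This identification descends along the split map $X'\times_MX\to X'$. Compatibility and uniqueness can be checked on the same covers. ∎

If $M=\mathrm{Crit}(f)$ with $U$ quasi-projective, Proposition 4.3(4) shows that $\Phi_M=\mathcal K_f|_M$. Hence $K_n^{\rm crit}(M)=KH_n(\mathrm{MF}(U,f))[\frac12]$.

**Theorem 5.3.** *Let $M_1\xleftarrow aL\xrightarrow bM_2$ be an oriented Lagrangian correspondence of quasi-projective derived schemes. There is a unique morphism*
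$$[L]:a^*\Phi_{M_1}\to b^!\Phi_{M_2}$$
*that restricts to $[Z]$ on every chart. The class of the diagonal is the identity, and*
$$[L_1\times_{M_2}L_2]=[L_2]\circ[L_1].$$
*There are associative pairings $\Phi_M\boxtimes\Phi_{M'}\to\Phi_{M\times M'}$ that commute with these classes.*

*Proof.* Take split charts $X_i\to M_i$, and an affine bundle $L'\to L$ with $L'$ affine. Then $Z=X_1\times_{M_1}L'\times_{M_2}X_2$ is a chart of $L$, and it is split over $L\times_{M_2}X_2$ and over $L$.

By smooth base change and purity, the pullback of $b^!\Phi_{M_2}$ to $Z$ is $b^!\Phi_{X_2}$. By (4.5), the two pullbacks of $[Z]$ to $Z\times_LZ$ agree. So $[Z]$ descends to a morphism $[L]$. Applying (4.5) to a common refinement shows that $[L]$ restricts correctly to every other chart.

For two correspondences, use the same $X_2$ for both. The chart $Z_1\times_{X_2}Z_2$ is then split over $L_1\times_{M_2}L_2$. Pullback to it is faithful, so the composition law follows from Proposition 4.3(3). The statement about the diagonal follows from Proposition 4.3(4).

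By Proposition 4.3(5), the pairings on charts commute with the maps $[j]$ and with all classes $[Z]$. They therefore descend, and have the stated properties. ∎

We can now define the two operations of the Introduction.

Regard a Lagrangian $L\to M$ as a correspondence from $M$ to a point. With $\pi:L\to\operatorname{Spec}\mathbb C$, we have $\operatorname{Hom}(1,\pi^!\mathcal K_0)=K_0(L,\mathbb Z[\frac12])$. So $[L]$ induces the pullback $L^!$.

Now regard $L$ as a correspondence from a point to $M$, and suppose that $b$ is proper. Then $\mu_L\in K_0^{\rm crit}(M)$ is the image of the unit of $\mathcal K_0$ under $[L]$ and the counit $b_*b^!\to\mathrm{id}$.

### 5.3. Quotient stacks

For an oriented stack $M$, put
$$K_n^{\rm crit}(M):=\lim_X\operatorname{Hom}(1[n],\Phi_X),$$
where the limit runs over charts and smooth maps between them. By Lemma 2.1, this agrees with the earlier definition for quasi-projective schemes. By a *quotient stack* we mean $[S/GL_N]$, where the derived scheme $S$ is equivariantly locally closed in the projective space of a representation.

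**Theorem 5.4.** *An oriented Lagrangian correspondence between quotient stacks, with $b$ projective, induces a homomorphism $K_*^{\rm crit}(M_1)\to K_*^{\rm crit}(M_2)$. These homomorphisms are compatible with identities, composition and external products.*

*Proof.* Fix a chart $X_2$, and put $Y=L\times_{M_2}X_2$. Take an affine bundle $Y'\to Y$ with $Y'$ affine. The $GL_N$-torsor on $Y'$ given by the map to $M_1=[S/GL_N]$ is pulled back from the frame bundle $\mathrm{Fr}$ of a Grassmannian. So $Y'\to M_1$ factors through $S'=(S\times\mathrm{Fr})/GL_N$, which is quasi-projective and smooth over $M_1$.

Take a split chart $X_1\to S'$. Then $Z=X_1\times_{S'}Y'$ is a chart of $L$ that is split over $Y$. An element $\gamma\in K_*^{\rm crit}(M_1)$ gives a section $[Z](a^*\gamma)$ of $b^!\Phi_{X_2}$ on $Z$.

By (4.5), this section descends to $Y$, is independent of the choices, and is compatible with smooth changes of $X_2$. Its pushforwards along the projective maps $Y\to X_2$ define an element of $K_*^{\rm crit}(M_2)$.

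For a composite, proper base change reduces the required identity to an identity on the charts $Z_1\times_{X_2}Z_2$, which is Proposition 4.3(3). Identities and products follow from Proposition 4.3(4) and (5). ∎

## 6. Comparison with the specialisation

Let $U$ be smooth and quasi-projective, and let $M=\mathrm{Crit}(f)$, with $f$ vanishing on $M_{\rm red}$. Let $L\to M$ be a quasi-projective Lagrangian with $\operatorname{vdim}L-\dim U$ even.

We recall the construction of [CO, §§2, 4]. The complex $T_{L/U}$ has a self-dual representative $\{T\to E\to T^*\}$. The Behrend-Fantechi cone $C$ lies in $E$, and on it the function $f/\lambda^2$ equals $q_E$, where $\lambda$ now denotes the parameter of the deformation to the normal cone.

For $F\in\mathrm{MF}(U,f)$, the graph construction gives a proper modification $\rho$ of the deformation space. The modification is flat over $\mathbb A^1$ and is an isomorphism over $\lambda\neq0$. It carries a matrix factorisation $\widetilde F$ of $f/\lambda^2$ that equals $F$ at $\lambda=1$. Let $\operatorname{sp}F$ be the pullback of $\rho_*(\widetilde F|_{\lambda=0})$ to $C$. Given an orientation of $E$, the Choa-Oh class is
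$$L^{\rm vir}_{(U,f)}(F)=\sqrt{\det T^*}\cdot h\big(\operatorname{sp}F\otimes c((E,-q_E),\tau)\big),$$
where $\tau$ is the tautological section.

**Theorem 6.1.** *Orientations of $E$ are the same as orientations of $L$ in the sense of Definition 4.4, and*
$$L^![F]=\sqrt{K_U}\cdot L^{\rm vir}_{(U,f)}(F)\qquad\text{in }K_0(L,\mathbb Z[\tfrac12]).$$

*Proof.* We first turn $E$ into an envelope. Take affine bundles $U'\to U$ and $Z\to L\times_UU'$ with affine total spaces. Embed $Z$ in an affine $V$ that is smooth over $U'$.

On $Z_{\rm cl}$, the complex $T_{Z/U}$ is represented by $\{T'\to E\to T^*\}$ with $T'=T\oplus T_{Z/L}$. After multiplying $V$ by an affine space, we may represent $T_{Z/U}\to T_{V/U}$ by the inclusion of a summand, $T_{V/U}|_Z=T'\oplus P$. Then
$$T_{Z/V}[1]=\{P\oplus E\to T^*\},\qquad C_{Z/V}=P\times_ZC|_Z .$$

The self-duality of $T_{L/U}$ is given by the $2$-form of the Lagrangian structure. So the symbol of $w=-f$ is zero on $P$ and is $-q_E$ on the other summand. Thus $N_x$ is coisotropic in
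$$\widetilde E:=(E,-q_E)\oplus H(P).$$

Replace $V$ by an étale neighbourhood of $Z$ over which $\widetilde E$ extends [St, Tag 07M5]. Lift the surjection $\widetilde E^*\to\mathcal I_Z|_{Z_{\rm cl}}$ to get a section $s$. Since $f/\lambda^2=q_E$ on the cone, the function $q_{\widetilde E}(s)+f$ lies in the cube of the ideal of $Z_{\rm cl}$. We can therefore change $q_{\widetilde E}$ by a form vanishing on $Z_{\rm cl}$ so that $q_{\widetilde E}(s)=-f$.

After shrinking $V$, this is an envelope. In particular $\mathfrak o(Z)=\mathfrak o(E)$. At each point this is the canonical identification of both sides with $\mathfrak o(H^1(T_{L/U}|_x))$, so it is compatible with refinement. This proves the first assertion.

Let $\pi:Z\to L$ be the projection. With our Thom classes, the definition of $L^!$ gives
$$\pi^*L^![F]\cdot\sqrt{\det\Omega_{Z/L}}=h\big(F\otimes c(\widetilde E,s)\big)\cdot\sqrt{K_V}. \tag{6.1}$$

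We now deform the right side. Equalities in $K_0(Z,\mathbb Z[\frac12])$ can be checked on the bundle of maximal isotropic subspaces. So we may assume that $\widetilde E$ has a positive maximal isotropic subbundle $\Lambda$.

On the deformation space of $Z\subset V$, the section $s/\lambda$ is regular, vanishes exactly on $Z\times\mathbb A^1$, and restricts to the tautological section of the central fibre. The graph construction commutes with smooth pullback [CO, §2.3]. Hence $\widetilde F\otimes(S_\Lambda,s/\lambda)$ is a $2$-periodic complex of vector bundles that is exact off $\rho^{-1}(Z\times\mathbb A^1)$.

Its cohomology pushes forward to a class in $K_0(Z\times\mathbb A^1)$, whose restrictions to $\lambda=1$ and $\lambda=0$ agree. Signed cohomology commutes with these restrictions [OS, Lemma 2.15] and with proper pushforward [CO, §6.2]. On the central fibre, the summand $H(P)$ contributes $\operatorname{th}(P)$, which undoes the pullback along $P$ up to the factor $\sqrt{\det P}$. We obtain
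$$h\big(F\otimes c(\widetilde E,s)\big)=\sqrt{\det P}\cdot\pi^*h\big(\operatorname{sp}F\otimes c((E,-q_E),\tau)\big).$$

Substitute this into (6.1), and use
$$K_V|_Z=K_U\otimes\det T^*\otimes\det\Omega_{Z/L}\otimes\det P^*.$$
Since $\pi^*$ is an isomorphism, the theorem follows. ∎

**Corollary 6.2.** *Let $L_1,L_2$ be projective oriented Lagrangians in an oriented quasi-projective $M$. Give the $(-2)$-symplectic scheme $L_1\times_ML_2$ the composite orientation. Then*
$$\chi\big(L_1\times_ML_2,\widehat{\mathcal O}^{\rm vir}\big)=\chi\big(L_2,\,L_2^!\,\mu_{L_1}\big).$$

*Proof.* Compose the correspondence $L_1$ from a point to $M$ with the correspondence $L_2$ from $M$ to a point. By Theorem 5.3, the right side is the Euler characteristic of $(L_1\times_ML_2)^!(1)$. By Theorem 6.1 with $U$ a point, and by [CO, §4.4], this class is $\widehat{\mathcal O}^{\rm vir}$. ∎

## Appendix A. Orientations and square roots

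**Proposition A.1.** *Let $M$ be a $(-1)$-symplectic stack. For either parity, a square root of $K_M=\det\mathbb L_M$ on $M_{\rm red}$ determines an orientation.*

*Proof.* For a chart $X$, there is a canonical isomorphism
$$K_M|_X\cong(K_U\otimes\det T_{X/M})^{\otimes2}$$
on $X_{\rm red}$ [Jo, Theorems 2.28 and 2.56], [BBBJ, §3]. At a point $x$, it is the product of an identification that is independent of the potential and the discriminant of the Hessian on $G_x$.

Let $\mathfrak o(X)$ be the torsor of isomorphisms $K_M^{1/2}|_X\cong K_U\otimes\det T_{X/M}$ whose square is this one. For a smooth map of charts $j:X'\to X$, the fibre of $j^*\mathfrak o(X)\otimes\mathfrak o(X')$ at $x$ is the set of isometries $\det G_x\to\det G'_x$.

Fix a large integer of the given parity. Near any point of any smooth $X\to M$ there is a chart of this weight: take a minimal embedding and add squares. It suffices to construct the orientation on charts of this weight, since it then extends to the others by gluing. For two such charts, $\dim G_x=\dim G'_x$.

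For the diagonal, the space $H$ in (3.2) is zero. So $W^\perp\subset W$ is isotropic, with reduction $W/W^\perp=(-G_x)\oplus G'_x$. Hence $\mathfrak o(j)_x=\mathfrak o((-G_x)\oplus G_x')$. Send an isometry $\gamma:G_x\to G'_x$ to the family containing the graph of $-\gamma$. This depends only on $\det\gamma$, and defines a bijection
$$\big(j^*\mathfrak o(X)\otimes\mathfrak o(X')\big)_x\longrightarrow\mathfrak o(j)_x. \tag{A.1}$$

We check that (A.1) is compatible with composition. For three charts, the isomorphism of Proposition 4.3(3) is the isotropic reduction of
$$(-G)\oplus G'\oplus(-G')\oplus G''$$
along the diagonal of $G'\oplus(-G')$. By naturality we may identify the three spaces and take both isometries to be the identity. The sum of the two graphs is $\{(u,-u,v,-v)\}$, and the preimage of the graph for the composite is $\{(u,v,v,-u)\}$. These subspaces have even dimension and meet in zero, so they lie in the same family.

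It remains to show that (A.1) is continuous in $x$. Suppose first that $X'$ is a pullback chart. By (4.4), the image of $\Lambda$ in $W/W^\perp$ is the graph of $-1$. So (A.1) matches the two given trivialisations.

By composition, we may now assume that $X'=X$. Two embeddings of $X$ in smooth varieties of the same dimension are isomorphic étale locally, so we may also assume that $U'=U$. The normal form of $\eta$ in the proof of Lemma 3.3 shows that the two potentials differ by some $Q\in\operatorname{Sym}^2\mathcal I_X$.

Consider the potential $f+tQ$ on the open subset of $X\times\mathbb A^1$ where it is nondegenerate. The bijection (A.1) is continuous along $t=0$. It is also continuous along each fibre over $X$, where the space $G_x$ is constant. These fibres are connected, so it is continuous everywhere, and in particular along $t=1$. ∎
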